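\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{problem}{Problem}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ke}{\mathcal{K}^n_e}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{A reverse Petty inequality and the area of unit spheres\\ in high dimensions}
\author{Claude}
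\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In all sufficiently high dimensions, Euclidean space is shown to be the unique normed space whose unit sphere has the largest Holmes--Thompson area. This fails in dimensions two to five. The result gives a sharp upper bound for the volume of the projection body in which ellipsoids are extremal. We also prove a Blaschke--Santal\'o inequality for the perimeter. The proofs combine a self-dual smoothing of convex bodies with projection bodies of non-convex sets of finite perimeter.
\end{abstract}

\section{Introduction}

Most of the classical affine inequalities for projection bodies compare them with the volume of the original body. The Petty projection inequality \cite{Petty71} says that, for given volume, ellipsoids have the largest polar projection body. It was extended to smooth domains by Zhang \cite{Zhang} and to sets of finite perimeter by Wang \cite{Wang}, and Lin \cite{Lin} proved the latter extension by Steiner symmetrization. Petty's stronger conjecture, that ellipsoids have the smallest projection body, is proved in recent preprints of Chen, Feng, Li, Xi and Xu \cite{CFLXX} for $n=3$ and of OpenAI \cite{OA} for $n\geq4$. The known sharp inequalities in the opposite direction have polytopes as extremals. Examples are Zhang's projection inequality \cite{Zhang91}, its symmetric form due to Li and Huang \cite{LH}, and Ball's reverse isoperimetric inequality \cite{Ball}.

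Projection bodies also measure area in normed spaces, since the area of Holmes and Thompson \cite{HT} is the anisotropic perimeter defined by the projection body of the dual unit ball. In this language, Petty's conjecture says that the Euclidean isoperimetric inequality holds in every normed space. A second basic question of the theory is how large the area of the unit sphere can be (see \cite{HT,Thompson,AT}). In the plane the answer is $8$, by Go\l\k{a}b's theorem. For Busemann's definition of area the answer is $2n\omega_{n-1}$, where $\omega_k$ is the volume of the Euclidean unit ball of $\R^k$, and the cube is extremal \cite{BP}. The same number bounds the Holmes--Thompson area. As far as we know it has remained the best general bound, although it exceeds the Euclidean value $n\omega_n$ by a factor of order $\sqrt n$.

This paper answers the question in all sufficiently high dimensions. In contrast with the reverse inequalities just mentioned, the extremal bodies are ellipsoids.

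Let $\Ke$ be the class of origin-symmetric convex bodies in $\R^n$ with nonempty interior, and let $K^*$ be the polar of $K$. For a bounded set $E$ of finite perimeter, we write $|E|$ for its volume, $P(E)$ for its perimeter and $\nu^E$ for the outer normal on its reduced boundary $\partial^*E$. Its projection body $\Pi E$ has support function
\[
h(\Pi E,z)=\frac12\int_{\partial^*E}|z\cdot\nu^E|\,d\mathcal H^{n-1}.
\]
In the normed space with unit ball $K\in\Ke$, the Holmes--Thompson area of $\partial E$ is
\[
\mu_K(\partial E)=\frac1{\omega_{n-1}}\int_{\partial^*E}h(\Pi K^*,\nu^E)\,d\mathcal H^{n-1}.
\]
In the following statements $n_0$ is an absolute constant.

\begin{theorem}\label{T1}
Let $n\geq n_0$ and $K\in\Ke$. Then
\begin{equation}\label{main}
\mu_K(\partial K)\leq n\omega_n,
\end{equation}
with equality if and only if $K$ is an ellipsoid.
\end{theorem}

\begin{theorem}\label{T2}
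Let $n\geq n_0$ and $K\in\Ke$. Then
\begin{equation}\label{per}
\inf_{T\in SL(n)}P(TK)\,P\big((TK)^*\big)\leq(n\omega_n)^2,
\end{equation}
with equality if and only if $K$ is an ellipsoid.
\end{theorem}

\begin{corollary}\label{C1}
Let $n\geq n_0$ and let $L\subset\R^n$ be a convex body, not necessarily symmetric.
\begin{enumerate}
\item[(i)] If $L$ has diameter at most $2$ in the norm of $K\in\Ke$, then $\mu_K(\partial L)\leq n\omega_n$.
\item[(ii)] We have $|\Pi L|\,\big|\big(\tfrac12(L-L)\big)^*\big|^{n-1}\leq(\omega_n\omega_{n-1})^n$, with equality if and only if $L$ is an ellipsoid.
\end{enumerate}
\end{corollary}

For $K\in\Ke$ and $n\ge n_0$, the theorem of \cite{OA}, Minkowski's first inequality and Theorem \ref{T1} give, in this order,
\[
\left(\frac{|K||K^*|}{\omega_n^2}\right)^{n-1}\leq\frac{|\Pi K||K^*|^{n-1}}{(\omega_n\omega_{n-1})^n}\leq\left(\frac{\mu_K(\partial K)}{n\omega_n}\right)^n\leq1 .
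\]
Thus Petty's conjecture and its reverse, Corollary \ref{C1}(ii), split the Blaschke--Santal\'o inequality into two sharp inequalities. By the isoperimetric inequality, Theorem \ref{T2} also strengthens the Blaschke--Santal\'o inequality. Our proofs use the Blaschke--Santal\'o inequality, but not \cite{CFLXX,OA}.

Some restriction on the dimension is necessary. For the cylinder $K=B^{n-1}\times[-1,1]$, the two ends contribute $2\omega_{n-1}$ to $\mu_K(\partial K)$ and the side contributes $4\omega_{n-2}$. Hence
\begin{equation}\label{cyl}
\frac{\mu_K(\partial K)}{n\omega_n}=\frac2\pi+\frac{2\omega_{n-1}}{n\omega_n},
\end{equation}
which exceeds $1$ for $2\leq n\leq5$. We do not compute $n_0$, and the dimensions $6\leq n<n_0$ remain open.

Section \ref{S2} collects notation and known results. In Section \ref{S3} we prove a stability estimate for the Blaschke--Santal\'o inequality. Stability was first obtained by B\"or\"oczky \cite{Bor}, but we need a bound that is linear in the deficit and almost independent of the dimension. We extract it from the time reversal coupling of Courtade, Fathi and Mikulincer \cite{CFM}, using a Poincar\'e inequality along the F\"ollmer process as in Eldan and Mikulincer \cite{EM} and Mikulincer \cite{Mik}.

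Stability alone cannot prove (\ref{main}), because cutting a small cap off a ball changes its volume and its isoperimetric ratio by amounts of the same order. In Section \ref{S4} we therefore apply to $K$ and $K^*$ the self-dual smoothing of Goebel \cite{Goebel}, which fills in such cuts. The main point is to choose the Euclidean structure, by a fixed point argument, so that the \emph{smoothed} body is isotropic. Every error term is then small compared with the Blaschke--Santal\'o deficit of the smoothed pair. In Section \ref{S5} we enclose $K$ and $K^*$, apart from negligible pieces, in star bodies built from the smoothed pair. We estimate the projection bodies of these star bodies by inequalities of Busemann and of Lutwak and Zhang.

\section{Preliminaries}\label{S2}

Throughout, $n$ is sufficiently large. The letters $c,C$ denote positive absolute constants, and $\Lambda$ denotes a quantity of the form $C(\ln n)^C$. All three may change from one occurrence to the next. We write $B^n$ for the Euclidean unit ball, $\sigma$ for the uniform probability measure on $S^{n-1}$, and $q(x)=|x|^2/2$. For matrices, $\|\cdot\|$ is the Hilbert--Schmidt norm.

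\subsection{Convex bodies and star bodies}

Our general reference is Schneider \cite{Schneider}. For $K\in\Ke$ let $\|\cdot\|_K$ be its norm and $\rho_K$ its radial function on $S^{n-1}$, and put
\[
\varphi_K=\tfrac12\|\cdot\|_K^2,\qquad v(K)=|K|/\omega_n=\int\rho_K^n\,d\sigma .
\]
A pair $M,M'\in\Ke$ is called \emph{admissible} if $M'\subset M^*$, or equivalently if
\begin{equation}\label{adm}
\varphi_M(x)+\varphi_{M'}(y)\geq x\cdot y\qquad\text{for all }x,y\in\R^n.
\end{equation}
Its \emph{deficit} $\delta(M,M')=-\ln\big(v(M)v(M')\big)$ is nonnegative by the Blaschke--Santal\'o inequality.

For continuous $F:S^{n-1}\to(0,\infty)$, let $\cR F(\theta')$ be the mean of $F$ over $S^{n-1}\cap\theta'^\perp$, and let
\[
\cC F(\theta')=\frac1{c_n}\int|\theta\cdot\theta'|F(\theta)\,d\sigma(\theta),\qquad c_n=\frac{2\omega_{n-1}}{n\omega_n}\geq\sqrt{\frac2{\pi n}} .
\]
Both operators are symmetric and fix constants. Norms and inner products of functions are taken with respect to $\sigma$. We have
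\begin{equation}\label{BLZ}
\langle\cR F,F'\rangle\leq\|F\|_{\frac n{n-1}}\|F'\|_{\frac n{n-1}},\qquad
\langle\cC F,F'\rangle\geq\|F\|_{\frac n{n+1}}\|F'\|_{\frac n{n+1}}.
\end{equation}
The first inequality follows from H\"older's inequality and Busemann's intersection inequality for star bodies \cite{Bus,Petty61}. The second is the case $p=1$ of the inequality of Lutwak and Zhang \cite{LZ}. The classical relation $(\Delta_{S^{n-1}}+n-1)\cC=(n-1)\cR$ says that, for Lipschitz $F$ with spherical gradient $\nabla F$,
\begin{equation}\label{ibp}
-\frac1{n-1}\int(\nabla F(\theta)\cdot\theta')\sgn(\theta\cdot\theta')\,d\sigma(\theta)=c_n(\cR F-\cC F)(\theta').
\end{equation}

\subsection{Projection bodies of sets of finite perimeter}

For bounded sets $E,E'$ of finite perimeter, define
\[
\cB(E,E')=\frac1{c_n(n\omega_n)^2}\int_{\partial^*E}\int_{\partial^*E'}|\nu^E\cdot\nu^{E'}|\,d\mathcal H^{n-1}d\mathcal H^{n-1}.
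\]
Then $\mu_K(\partial E)=n\omega_n\cB(E,K^*)$, and $\cB(K,K^*)$ is a linear invariant of $K$ which equals $1$ for ellipsoids. If $L,L'$ are star bodies with positive Lipschitz radial functions, put $F=\rho_L^{n-1}$ and $\xi=\nabla\ln\rho_L$, and define $F',\xi'$ in the same way. In polar coordinates,
\begin{align}
\cB(L,L')&=\frac1{c_n}\iint\big|(\theta-\xi(\theta))\cdot(\theta'-\xi'(\theta'))\big|\,F(\theta)F'(\theta')\,d\sigma\,d\sigma,\label{polar}\\
P(L)&=n\omega_n\int F\sqrt{1+|\xi|^2}\,d\sigma.\label{polarP}
\end{align}
For $L=K\in\Ke$, the vector $(\theta-\xi)/\rho_K$ is the gradient of $\|\cdot\|_K$ and lies in $K^*$. So for the pair $K,K^*$ the integrand in (\ref{polar}) is at most $\rho_K^n(\theta)\rho_{K^*}^n(\theta')$. In particular,
\begin{equation}\label{crude}
\cB(K,K^*)\leq c_n^{-1}e^{-\delta(K,K^*)}.
\end{equation}

\begin{lemma}\label{Lmono}
If the convex bodies $K,K'$ are contained in the bounded sets of finite perimeter $E,E'$, respectively, then $\cB(K,K')\leq\cB(E,E')$ and $P(K)\leq P(E)$.
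\end{lemma}
\begin{proof}
Almost every line in a given direction that meets the interior of $K$ meets $\partial^*E$ at least twice. By the co-area formula, $\Pi K\subset\Pi E$. Averaging the support functions gives $P(K)\leq P(E)$. Integrating them over $\partial K'$ gives $\cB(K,K')\leq\cB(E,K')$. In the same way $\cB(E,K')\leq\cB(E,E')$.
\end{proof}

\subsection{Log-concave random vectors}

A random vector is \emph{isotropic} if it is centered and has covariance $I$. We write $h(X)$ for entropy, $D(X\|Y)$ for relative entropy, and $H(X)=D(X\|G)$ with $G$ standard Gaussian. If $X,Y$ have densities $f,g$, then
\begin{equation}\label{ent}
\E\Big|\ln\frac fg(X)\Big|\leq D(X\|Y)+1,\qquad \Pb(X\in E)\ln\frac1{\Pb(Y\in E)}\leq D(X\|Y)+1 .
\end{equation}
Let $W_2$ be the quadratic Wasserstein distance, let $\mathcal T(X,Y)$ be the maximum of $\E\,X\cdot Y$ over all couplings, and put
\begin{equation}\label{Delta}
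\Delta(X,Y)=H(X)+H(Y)-\tfrac12W_2^2(X,Y)=\mathcal T(X,Y)+n\ln2\pi-h(X)-h(Y).
\end{equation}
We use the following results.

\begin{enumerate}
\item[(F1)] (Fathi \cite{Fathi}.) If $X,Y$ are centered and $H(X),H(Y)<\infty$, then $\Delta(X,Y)\geq0$.
\item[(F2)] (Klartag \cite{Klartag}.) An isotropic log-concave $X$ in $\R^n$ satisfies $\operatorname{Var}f(X)\leq C\ln n\;\E|\nabla f(X)|^2$.
\item[(F3)] (See \cite{BGVV}.) An isotropic log-concave density on $\R$ or $\R^2$ is at most $Ce^{-c|z|}$.
\item[(F4)] (Bourgain \cite{Bourgain}; Nazarov, Sodin and Volberg \cite{NSV}.) Let $U$ be uniform on a convex body and let $p$ be a quadratic polynomial. If $\Pb(|p(U)|\leq b)\geq2/3$, then $\Pb(|p(U)|>tb)\leq Ce^{-c\sqrt t}$ for all $t>0$.
\item[(F5)] (Lov\'asz and Simonovits \cite{LS}.) If a convex body $K$ is partitioned into sets $K_1,K_2,K_3$ with $\operatorname{dist}(K_1,K_2)\geq d$, then $|K_3|\geq d\min\{|K_1|,|K_2|\}/\operatorname{diam}K$.
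\item[(F6)] (Bakry and Ledoux \cite{BL}.) Let $\Psi$ be the tail function of a standard Gaussian variable. If $E,E'\subset S^{n-1}$ are at geodesic distance at least $d$ and $1-\sigma(E')\leq\Psi(\tau)$, then $\sigma(E)\leq\Psi(\tau+d\sqrt{n-2})$.
\end{enumerate}

For $K\in\Ke$, let $X_K$ be the random vector with density $(2\pi)^{-n/2}v(K)^{-1}e^{-\varphi_K}$. It can be written as
\begin{equation}\label{rep}
X_K=R\,\rho_K(\Theta_K)\,\Theta_K,
\end{equation}
where $R$ is distributed as $|G|$, and $\Theta_K$ is independent of $R$ with law $\rho_K^n\,d\sigma/v(K)$. In particular $\E\varphi_K(X_K)=n/2$. Put $Q_K=q-\varphi_K$, so that the logarithm of the density of $X_K$ with respect to $G$ is $Q_K-\ln v(K)$. For an admissible pair with deficit $\delta$, (\ref{adm}) and (\ref{Delta}) give
\begin{equation}\label{split}
\mathcal T(X_M,X_{M'})\leq n,\qquad \delta=\Delta(X_M,X_{M'})+\big(n-\mathcal T(X_M,X_{M'})\big).
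\end{equation}

\begin{lemma}\label{Lconc}
Let $K\in\Ke$ and $b\geq1$, and suppose that $\Pb(|Q_K(X_K)|\leq b)\geq3/4$. Then $\E|Q_K(X_K)|\leq Cb$, and for $t>0$,
\[
\Pb\big(n|\rho_K^2(\Theta_K)-1|>tb\big)\leq Ce^{-c\sqrt t},\qquad \Pb\big(|Q_K(X_K)|>tb\big)\leq Ce^{-c\sqrt t}+e^{-cn}.
\]
\end{lemma}
\begin{proof}
Let $Z=n(\rho_K^2(\Theta_K)-1)$, so that $Q_K(X_K)=R^2Z/(2n)$. Since $n/2\leq R^2\leq2n$ outside an event of probability $e^{-cn}$, we have $\Pb(|Z|\leq4b)\geq0.74$. Let $s$ be an independent standard exponential variable. Then $U=e^{-s/n}\rho_K(\Theta_K)\Theta_K$ is uniform on $K$, and $p(U)=n(|U|^2-1)$ satisfies
\[
e^{-2s/n}|Z|-2s\leq|p(U)|\leq|Z|+2s .
\]
The upper bound on $\{s\leq3\}$ gives $\Pb(|p(U)|\leq10b)\geq2/3$. The lower bound on $\{s\leq1\}$ and (F4) give the tail estimate for $Z$. The assertions about $Q_K$ follow from it.
\end{proof}

\begin{lemma}\label{L2d}
Let $Y$ be centered and log-concave, with $s_0^2I\leq\Cov Y\leq s_1^2I$ and $s_0>0$. For $\theta\in S^{n-1}$ and $\xi\perp\theta$,
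\[
\E\big(2|\xi\cdot Y|-|\theta\cdot Y|\big)_+\leq C|\xi|^2s_1^2/s_0 .
\]
\end{lemma}
\begin{proof}
Assume $\xi\ne0$. There is an isotropic log-concave $Z$ in $\R^2$ with $|\theta\cdot Y|\geq s_0|Z_1|$ and $|\xi\cdot Y|\leq s_1|\xi||Z|$. The integrand is at most $2s_1|\xi||Z|$. It vanishes unless $Z$ lies in a double sector of angle at most $Cs_1|\xi|/s_0$. Now integrate using (F3).
\end{proof}

\section{Stability of the Blaschke--Santal\'o inequality}\label{S3}

In this section $M,M'$ is an admissible pair with deficit $\delta$, and $X=X_M$, $Y=X_{M'}$. We assume that $X$ is isotropic and put $S=(\Cov Y)^{1/2}$.

\begin{theorem}\label{T3}
We have $\frac12e^{-\delta}I\leq S\leq C(1+\delta)I$ and
\[
H(X)+H(Y)+|\ln v(M)|+|\ln v(M')|\leq C(1+\delta)^2\,\delta\ln n .
\]
\end{theorem}

The proof rests on two lemmas.

\begin{lemma}\label{LW}
$W_2^2(X,G)\leq C\delta\ln n$.
\end{lemma}
\begin{proof}
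We use standard facts on the F\"ollmer process, for which see \cite{EM,CFM}. Given a Brownian motion $(B_t)_{0\le t\le1}$ with filtration $(\mathcal F_t)$, there is an adapted process $\zeta_t=B_t+\int_0^tu_s\,ds$ with $\zeta_1=X$. It has the law of $tX$ plus an independent Brownian bridge. The drift $u_t$ is a centered martingale, and it is a smooth function of $\zeta_t$ with Jacobian $(\Gamma_t-I)/(1-t)$, where $\Gamma_t=\Cov(X\mid\mathcal F_t)/(1-t)$. Moreover,
\begin{equation}\label{Fo}
X=\int_0^1\Gamma_t\,dB_t,\qquad du_t=\frac{\Gamma_t-I}{1-t}\,dB_t,\qquad 2H(X)=\int_0^1\frac{\E\|\Gamma_t-I\|^2}{1-t}\,dt .
\end{equation}
Since $X$ is log-concave, $0\le\Gamma_t\leq I/t$. Since $X$ is isotropic, $I-\E\Gamma_t=(1-t)\E\,u_t\otimes u_t$. Put $V(t)=\E\|\Gamma_t-\E\Gamma_t\|^2$.

First we show that
\begin{equation}\label{tV}
\int_0^1tV(t)\,dt\leq8\delta .
\end{equation}
As in \cite{CFM}, construct $Y$ in the same way from the reversed Brownian motion $B_1-B_{1-t}$. Expand $X-B_1$ and $Y-B_1$ in iterated integrals of $B$. Let $f_k$ and $g_k$, $k\geq1$, be the tensor-valued kernels, defined on $\{0<t_1<\dots<t_k<1\}$. By (\ref{Fo}) and It\^o's isometry,
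\[
2H(X)=\sum_k\int\frac{|f_k|^2}{1-t_k},\qquad 2H(Y)=\sum_k\int\frac{|g_k|^2}{t_1},\qquad W_2^2(X,Y)\leq\sum_k\int|f_k-g_k|^2 .
\]
The Cauchy--Schwarz inequality gives
\[
|f_k-g_k|^2\leq(1-t_k+t_1)\left(\frac{|f_k|^2}{1-t_k}+\frac{|g_k|^2}{t_1}\right).
\]
Let $J_t$ be the sum of the iterated integrals of $f_k\mathbf 1_{\{t_1<t<t_k\}}$. By (\ref{split}),
\begin{equation}\label{J}
2\delta\geq2\Delta(X,Y)\geq\sum_k\int\frac{t_k-t_1}{1-t_k}|f_k|^2\geq\int_0^1\frac{\E|J_t|^2}{1-t}\,dt .
\end{equation}
We have $X-\E(X\mid\mathcal F_t)=J_t+Z_t$, where $Z_t$ depends only on the increments of $B$ after time $t$. Thus $Z_t$ is centered, independent of $\mathcal F_t$ and uncorrelated with $J_t$. It follows that $\Cov Z_t\leq(1-t)\E\Gamma_t\leq\frac{1-t}tI$, and that
\[
(1-t)\Gamma_t-\Cov Z_t=\E\big(J_t\otimes(J_t+Z_t)+Z_t\otimes J_t\mid\mathcal F_t\big).
\]
Now $\|\E\,J\otimes Z\|^2\leq s\,\E|J|^2$ whenever $\E\,Z\otimes Z\leq sI$. Applying this conditionally to both terms, we get
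\[
(1-t)^2V(t)\leq\E\|(1-t)\Gamma_t-\Cov Z_t\|^2\leq4\,\frac{1-t}t\,\E|J_t|^2 .
\]
Together with (\ref{J}), this proves (\ref{tV}).

Next we remove the factor $t$. The function $m(t)=\E|u_t|^2$ is nondecreasing. Since $0\leq I-\E\Gamma_t\leq I$,
\begin{equation}\label{m}
(1-t)^2m'(t)=V(t)+\|I-\E\Gamma_t\|^2\leq V(t)+\tr(I-\E\Gamma_t)\leq V(t)+m(t).
\end{equation}
By (F2), the Poincar\'e constant of $\zeta_t$ is at most $Ct^2\ln n+t$. This is at most $1/4$ for $t\leq t_0:=c/\sqrt{\ln n}\le1/8$. For such $t$, the Poincar\'e inequality applied to $u_t$ gives $m\leq m'/4$, and then (\ref{m}) gives $m(t)\leq V(t)/2$. Integrating against $t\,dt$ over $[t_0/2,t_0]$ and using (\ref{tV}), we obtain $m(t_0/2)\leq C\delta/t_0^2$. Since $V\leq m'$,
\[
\int_0^1V\,dt\leq m(t_0/2)+16\delta/t_0\leq C\delta\ln n .
\]

Finally, $X$ is the sum of the Gaussian vector $\int_0^1\E\Gamma_t\,dB_t$ and an uncorrelated vector $N$ with $\E|N|^2=\int_0^1V$. Replacing $N$ by an independent Gaussian vector with the same covariance produces a standard Gaussian vector. Hence $W_2^2(X,G)\leq2\int_0^1V$.
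\end{proof}

\begin{lemma}\label{LS}
$\frac12e^{-\delta}I\leq S\leq C(1+\delta)I$.
\end{lemma}
\begin{proof}
Let $\theta\in S^{n-1}$. The densities of $\theta\cdot X$ and $\theta\cdot Y$ are maximal at $0$. By the Blaschke--Santal\'o inequality in $\theta^\perp$, the product of the two maxima satisfies
\[
\frac{e^\delta}{2\pi}\,\frac{|M\cap\theta^\perp|\,|M'\cap\theta^\perp|}{\omega_{n-1}^2}\leq\frac{e^\delta}{2\pi}.
\]
A density with variance $s^2$ has maximum at least $1/(s\sqrt{12})$. So $|S\theta|\geq\frac\pi6e^{-\delta}$, which proves the lower bound.

Now let $\theta$ be a unit eigenvector for the largest eigenvalue $s$ of $S$. Let $\alpha(x)$ be the number $\varepsilon\,\theta\cdot x$ truncated to $[-1,1]$. By (F3), we can fix an absolute $\varepsilon>0$ such that $\E(\alpha(Z)-\varepsilon\,\theta\cdot Z)^2\leq\varepsilon^2/100$ for every isotropic log-concave $Z$. Multiply the densities of $X$ and $Y$ by $1+\alpha(x)$ and $1+\alpha(S^{-1}y)$, respectively. As $\alpha$ is odd, we obtain random vectors $X_+,Y_+$ for which even functions have the same expectations as before. Therefore
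\[
\mathcal T(X_+,Y_+)\leq n,\qquad h(X_+)+h(Y_+)\geq h(X)+h(Y)-2\ln2=n\ln2\pi+n-\delta-2\ln 2.
\]
By isotropy, $\E X_+=\varepsilon(\theta+z)$ and $\E Y_+=\varepsilon S(\theta+z')$ with $|z|,|z'|\leq1/10$. Hence $\E X_+\cdot\E Y_+\geq\varepsilon^2s/2$. Applying (F1) to the centered versions of $X_+$ and $Y_+$ gives
\[
n\geq\mathcal T(X_+,Y_+)\geq\varepsilon^2s/2+n-\delta-2\ln2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Lemma \ref{LW} also applies to the admissible pair $S^{-1}M',SM$. So $X$ and the isotropic vector $\hat Y=S^{-1}Y$ can be coupled with $\E|X-\hat Y|^2\leq C\delta\ln n$. For this coupling,
\[
n\geq\E\,X\cdot S\hat Y=\tr S-\tfrac12\E\,(X-\hat Y)\cdot S(X-\hat Y).
\]
Let $s_i$ be the eigenvalues of $S$. By Lemma \ref{LS}, $\sum(s_i-1)\leq C(1+\delta)\delta\ln n$. Since Gaussians maximize entropy for a given covariance, $\sum\ln s_i\geq-\delta$. From $(s-1)^2\leq2\max\{1,s\}(s-1-\ln s)$ we deduce that $\sum(s_i-1)^2\leq C(1+\delta)^2\delta\ln n$. Therefore
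\[
H(X)+H(Y)=\delta+\tfrac12\sum(s_i^2-1)\leq C(1+\delta)^2\delta\ln n .
\]
Finally, $\E Q_M(X)=0$ gives $\ln v(M)=-H(X)$, and then $\ln v(M')=H(X)-\delta$.
\end{proof}

\section{Definition and basic properties of the smoothed bodies}\label{S4}

From now on we fix
\[
\lambda=n^{-1/4},\qquad a=n^{1/10},\qquad r=e^{a/n}.
\]
Note that $\lambda a\to0$ and $a^2/n\to0$. For $K\in\Ke$, define the \emph{smoothed body} $M=M(K)$ by
\begin{equation}\label{defM}
\varphi_M(x)=q(x)+(1-2\lambda)\inf_{z\in\R^n}\Big\{\varphi_K(z)-q(z)+\frac{|x-z|^2}{2\lambda}\Big\}.
\end{equation}
This is a form of the smoothing in \cite{Goebel}.

\begin{proposition}\label{P1}
Formula (\ref{defM}) defines a body $M\in\Ke$ which depends continuously on $K$. The gradient of $\varphi_M$ is $\lambda^{-1}$-Lipschitz, $\lambda^{1/2}\leq\rho_M\leq\lambda^{-1/2}$, and
\begin{equation}\label{dom}
\varphi_M\leq2\lambda q+(1-2\lambda)\varphi_K .
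\end{equation}
The pair $M(K),M(K^*)$ is admissible.
\end{proposition}
\begin{proof}
Completing the square gives
\[
\varphi_M(x)=\frac\lambda{1-\lambda}q(x)+(1-2\lambda)\inf_z\Big\{\varphi_K(z)+\frac{1-\lambda}{2\lambda}\Big|z-\frac x{1-\lambda}\Big|^2\Big\}.
\]
The infimum is a Moreau envelope. So $\varphi_M$ is even, convex, $2$-homogeneous and continuous in $K$, and its gradient has Lipschitz constant at most $\frac\lambda{1-\lambda}+\frac{1-2\lambda}{\lambda(1-\lambda)}=\frac{1-\lambda}\lambda$. In particular, $\lambda q\leq\varphi_M\leq q/\lambda$. Taking $z=x$ in (\ref{defM}) gives (\ref{dom}). For all $z,z'$,
\[
(\varphi_K-q)(z)+(\varphi_{K^*}-q)(z')\geq-\frac{|z-z'|^2}2\geq-\frac{|x-z|^2}{2\lambda}-\frac{|x-y|^2}{2(1-2\lambda)}-\frac{|y-z'|^2}{2\lambda}.
\]
Hence $\varphi_{M(K)}(x)+\varphi_{M(K^*)}(y)\geq q(x)+q(y)-q(x-y)=x\cdot y$.
\end{proof}

The smoothing does not commute with linear maps. The next proposition selects the position of $K$ in which we use it.

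\begin{proposition}\label{P2}
Suppose that $K\in\Ke$ and $\delta(K,K^*)\leq\ln n$. After replacing $K$ by a suitable linear image, the bodies $M=M(K)$ and $M'=M(K^*)$ have the following properties.
\begin{enumerate}
\item[(i)] $X_M$ is isotropic and $\delta(M,M')\leq\ln n+2$.
\item[(ii)] $|\ln v(K)|$, $|\ln v(K^*)|$, $\E|Q_K(X_K)|$ and $\E|Q_{K^*}(X_{K^*})|$ are at most $\Lambda$.
\end{enumerate}
\end{proposition}
\begin{proof}
For a positive definite matrix $A$, put $K_A=A^{1/2}K$, so that $K_A^*=A^{-1/2}K^*$. Let $\mathcal S$ be the set of those $A$ for which
\[
\E|X_{K_A}|^2=\tr(A\Cov X_K)\leq n+\lambda^{-1},\qquad \E|X_{K_A^*}|^2=\tr(A^{-1}\Cov X_{K^*})\leq n+\lambda^{-1}.
\]
This set is compact and convex. It contains $(\Cov X_K)^{-1}$: in that position, Theorem \ref{T3} for the pair $K_A,K_A^*$ gives $\E|X_{K_A^*}|^2-n=2H(X_{K_A^*})+2\ln v(K_A^*)\leq\Lambda$. For $A\in\mathcal S$, define
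\[
\Phi(A)=\big(\Cov X_{A^{-1/2}M(K_A)}\big)^{-1}.
\]
The map $\Phi$ is continuous. We claim that $\Phi(\mathcal S)\subset\mathcal S$.

Let $\ell=\ln\big(|M(K_A)|/|K_A|\big)$ and $\ell'=\ln\big(|M(K_A^*)|/|K_A^*|\big)$. By (\ref{dom}),
\[
0\leq D(X_{K_A}\|X_{M(K_A)})\leq2\lambda\,\E Q_{K_A}(X_{K_A})+\ell\leq1+\ell,
\]
and likewise for $K_A^*$ with $\ell'$. If $\delta$ is the deficit of $M(K_A),M(K_A^*)$, then $\ell+\ell'+\delta=\delta(K,K^*)\leq\ln n$. Hence $\delta$, $|\ell|$, $|\ell'|$ and the two relative entropies are all at most $\ln n+2$.

Put $T=\Phi(A)^{1/2}A^{-1/2}$ and
\[
L=TK_A=K_{\Phi(A)},\qquad N=TM(K_A),\qquad N'=T^{-t}M(K_A^*).
\]
These linear maps preserve the five quantities just bounded. The pair $N,N'$ is admissible and $X_N$ is isotropic. Theorem \ref{T3} and (\ref{ent}) give $\E|Q_N(X_N)|\leq\Lambda$. By Markov's inequality and Lemma \ref{Lconc}, there is $b\leq\Lambda$ with
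\[
\Pb(|Q_N(X_N)|>b)\leq e^{-(\ln n)^2}.
\]
Since $D(X_L\|X_N)\leq\ln n+2$, the two parts of (\ref{ent}) now give
\[
\Pb(|Q_N(X_L)|>b)\leq\tfrac18,\qquad \E\big|(Q_L-Q_N)(X_L)+\ell\big|\leq\ln n+3 .
\]
So $|Q_L(X_L)|\leq\Lambda$ with probability at least $3/4$, and Lemma \ref{Lconc} yields $\E|Q_L(X_L)|\leq\Lambda$. The same argument with $N'$ in place of $N$ yields $\E|Q_{L^*}(X_{L^*})|\leq\Lambda$. Thus $\E|X_L|^2$ and $\E|X_{L^*}|^2$ are at most $n+\Lambda\leq n+\lambda^{-1}$, which proves the claim.

By Brouwer's theorem, $\Phi$ has a fixed point $A$. For this $A$ we have $T=I$, and the estimates above prove the proposition for $K_A$. The bounds on $|\ln v(K_A)|$ and $|\ln v(K_A^*)|$ follow from Theorem \ref{T3} and the bounds on $\ell,\ell'$.
\end{proof}

For the rest of the section, $K,M,M'$ are as in Proposition \ref{P2} and $\delta=\delta(M,M')$. This number may be much smaller than $\delta(K,K^*)$, so it is essential that the following bounds are proportional to $\delta$. Put $\chi(t)=\min\{t^2,|t|\}$.

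\begin{proposition}\label{P3}
Let $N$ be $M$ or $M'$, and put $w=n\ln\rho_N$. Then
\[
|\E w(\Theta_N)|+\E\chi(w(\Theta_N))\leq\Lambda\delta,\qquad \int\rho_N^{n-2}|\nabla\ln\rho_N|^2d\sigma\leq\frac{\Lambda\delta}{n\lambda}\,v(N).
\]
\end{proposition}
\begin{proof}
Let $w_0=w(\Theta_N)-\ln v(N)$. Then $\E e^{-w_0}=1$, and $\E w_0$ is the relative entropy of $\Theta_N$ with respect to $\sigma$, which is at most $H(X_N)$. By Theorem \ref{T3},
\begin{equation}\label{w0}
\E(e^{-w_0}-1+w_0)=\E w_0\leq\Lambda\delta,\qquad|\ln v(N)|\leq\Lambda\delta .
\end{equation}
Since $\chi(t)\leq C(e^{-t}-1+t)$ and $\chi(s+t)\leq4\chi(s)+4\chi(t)$, the first assertion follows.

Let $N'$ be the other body of the pair, and couple $X=X_N$ and $Y=X_{N'}$ optimally. For each $y$, the function $x\mapsto\varphi_N(x)+\varphi_{N'}(y)-x\cdot y$ is nonnegative and has a $\lambda^{-1}$-Lipschitz gradient. It is therefore at least $\frac\lambda2|\nabla\varphi_N(x)-y|^2$. By (\ref{split}) and (F1),
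\[
\E|\nabla\varphi_N(X)-Y|^2\leq2\delta/\lambda,\qquad\E|X-Y|^2\leq2H(X)+2H(Y)\leq\Lambda\delta .
\]
Thus $\E|\nabla\varphi_N(X)-X|^2\leq\Lambda\delta/\lambda$. In the notation (\ref{rep}), the component of $\nabla\varphi_N(X)-X$ orthogonal to $X$ is $-R\rho_N^{-1}\nabla\ln\rho_N$, evaluated at $\Theta_N$. Since $\E R^2=n$, this proves the second assertion.
\end{proof}

\begin{proposition}\label{P4}
Let $L$ be $K$ or $K^*$. Then $L\subset3nB^n$ and
\[
\int_{\{\rho_L>r\}}\rho_L^n\,d\sigma\leq\delta n^{-3}v(L).
\]
\end{proposition}
\begin{proof}
We treat $L=K$. For $K^*$, exchange $M$ and $M'$. Let $U$ be uniform on $K$. Then $\E|U|^2\leq\E|X_K|^2/n\leq2$. If $x\in K$, the subset $(1-\frac1n)K+\frac xn$ of $K$ has centroid $x/n$ and at least a quarter of the volume. So $|x|^2\leq8n^2$.

By Proposition \ref{P2}(ii) and Lemma \ref{Lconc},
\begin{equation}\label{rough}
\Pb\big(\rho_K^n(\Theta_K)>e^{a-2}\big)\leq Ce^{-\sqrt{a/\Lambda}}\leq n^{-4}.
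\end{equation}
This proves the assertion when $\delta\geq1/n$. Assume now that $\delta<1/n$, and let
\[
E=\{\rho_K^n>e^{a-2}\},\qquad E'=\{\rho_{M'}^n\geq1/2\}.
\]
For $t\leq-1/2$ we have $e^{-t}\leq C(e^{-t}-1+t)$. So (\ref{w0}) for $M'$ gives $1-\sigma(E')\leq\Lambda\delta$. Write this last bound as $\Psi(\tau)$, where $1\leq\tau\leq\infty$.

By (\ref{dom}), $\rho_M^n\geq e^{(a-2)(1-4\lambda)}\geq e^{a-3}$ on $E$. Admissibility then gives $\theta\cdot\theta'\leq e^{-(a-4)/n}$ for $\theta\in E$ and $\theta'\in E'$. Since $1-\cos d\leq d^2/2$, the distance $d$ between the two sets satisfies $d\sqrt{n-2}\geq t:=\sqrt{2(a-5)}$. By (F6),
\[
\sigma(E)\leq\Psi(\tau+t)\leq\Psi(\tau)e^{-\tau t-t^2/2}\leq\Lambda\delta\,e^{-a-\sqrt a}.
\]
Hence the part of $K$ in the shell $\{e^{a-2}<|x|^n\leq e^{a-1}\}$ has volume at most $\omega_n\Lambda\delta e^{-\sqrt a}$. The shell has width at least $1/n$, and by (\ref{rough}) it surrounds at least half of the volume of $K$. Therefore (F5) gives
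\[
(1-e^{-1})\int_{\{\rho_K>r\}}\rho_K^n\,d\sigma\leq\frac{|K\cap\{|x|^n>e^{a-1}\}|}{\omega_n}\leq n^2\Lambda\delta\,e^{-\sqrt a}.
\]
Since $v(K)\geq e^{-\Lambda}$, the proof is complete.
\end{proof}

\section{Proof of the main theorems}\label{S5}

In the next two lemmas, $K,M,M'$ and $\delta$ are still as in Proposition \ref{P2}. We write $\eta$ for any quantity of the form $\Lambda n^{-1/4}$, so that $\eta\delta\leq1$. Put $\kappa=2\lambda/(1-2\lambda)$, and define a star body $L$, which need not be convex, by
\begin{equation}\label{defL}
\rho_L^2=\frac{\rho_M^2}{1-\kappa\,(\min\{\rho_M,r\}^2-1)} .
\end{equation}
Define $L'$ in the same way from $M'$. Let $F,\xi,F',\xi'$ be associated with $L,L'$ as in (\ref{polar}).

\begin{lemma}\label{Lmaj}
We have $K\cap rB^n\subset L$ and $F\leq e\rho_M^{n-1}$. Moreover,
\begin{gather}
\|F\|_{\frac n{n-1}}\leq v(M)e^{\eta\delta},\qquad\|F\|_{\frac n{n+1}}\geq v(M)e^{-\eta\delta},\label{norms}\\
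\int F|\xi|\,d\sigma\leq v(M)\big(\Lambda n^{-3/4}\delta\big)^{1/2},\qquad\int F|\xi|^2d\sigma\leq v(M)\Lambda n^{-5/8}\delta .\label{slopes}
\end{gather}
The corresponding statements hold for $K^*,M',L'$.
\end{lemma}
\begin{proof}
Write $\rho=\rho_M$. Inequality (\ref{dom}) is equivalent to $\rho_K^{-2}\geq\rho^{-2}(1-\kappa(\rho^2-1))$. So $\rho_K\leq\rho_L$ where $\rho\leq r$. Where $\rho>r$ we have $\rho_L>r$. This proves the inclusion.

Let $w=n\ln\rho$ and $g=n\ln(\rho_L/\rho)$. We claim that
\begin{equation}\label{g}
g\leq1,\qquad|g|\leq2\kappa|w|,\qquad|g-\kappa w|\leq C\kappa\chi(w).
\end{equation}
If $w\leq a$, then $g=-\frac n2\ln(1-\kappa s)$ with $s=e^{2w/n}-1\in(-1,3a/n]$. Both $ns^2$ and $|\frac n2s-w|$ are at most $C\min\{w^2/n,|w|\}$, and $|s|\le 3|w|/n$. This gives (\ref{g}). If $w>a$, then $0\leq g\leq2\kappa a$ and $\chi(w)=w$, so (\ref{g}) holds again. In particular $F\leq e\rho^{n-1}$.

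For $t\leq1$ we have $e^t\leq1+t+C\chi(t)$. Taking expectations with respect to $\Theta_M$, we get from (\ref{g}) and Proposition \ref{P3} that $\E e^g\leq1+\eta\delta$ and $|\E g|\leq\eta\delta$. With $\beta=\frac{n-1}{n+1}$, these bounds and Jensen's inequality give
\[
\int\rho_L^n\,d\sigma=v(M)\,\E e^g\leq v(M)e^{\eta\delta},\qquad
\int\rho_L^{n\beta}d\sigma=v(M)\,\E e^{\beta g-(1-\beta)w}\geq v(M)e^{-\eta\delta}.
\]
Raise these to the powers $1-\frac1n$ and $1+\frac1n$, respectively. Since $|\ln v(M)|\leq\Lambda\delta$, we obtain (\ref{norms}).

Differentiating (\ref{defL}) shows that $|\xi|\leq2|\nabla\ln\rho|$ almost everywhere. Both parts of (\ref{slopes}) now follow from Proposition \ref{P3}. For the first use the Cauchy--Schwarz inequality, and for the second use $\rho\leq\lambda^{-1/2}$.
\end{proof}

\begin{lemma}\label{Lexp}
$\cB(L,L')\leq e^{-\delta}+\eta\delta$.
\end{lemma}
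\begin{proof}
For real $t,b$ with $t\neq0$ we have $|t-2b|\leq|t|-2b\sgn t+2(2|b|-|t|)_+$. Take $t=\theta\cdot\theta'$, $b=\xi\cdot\theta'$ and $b'=\xi'\cdot\theta$. Since $|t-b-b'|\leq\frac12|t-2b|+\frac12|t-2b'|$,
\[
|(\theta-\xi)\cdot(\theta'-\xi')|\leq\big[|t|-(b+b')\sgn t\big]+(2|b|-|t|)_++(2|b'|-|t|)_++|\xi||\xi'| .
\]
Inserting this in (\ref{polar}) gives $\cB(L,L')\leq I_0+I_1+I_2+I_3$, with one integral for each of the four terms.

Since $F\xi=\nabla F/(n-1)$, we obtain from (\ref{ibp}), (\ref{BLZ}) and (\ref{norms}) that
\[
I_0=2\langle\cR F,F'\rangle-\langle\cC F,F'\rangle\leq e^{-\delta}\big(2e^{\eta\delta}-e^{-\eta\delta}\big)\leq e^{-\delta}+C\eta\delta .
\]

For $I_1$, use $F'\leq e\rho_{M'}^{n-1}\leq e\lambda^{-1}\rho_{M'}^{n+1}$. If $f$ is a $1$-homogeneous function, then (\ref{rep}) and $c_n\E R=\sqrt{2/\pi}$ give
\[
\frac1{c_n}\int f\rho_{M'}^{n+1}d\sigma=\sqrt{\frac\pi2}\;v(M')\,\E f(X_{M'}).
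\]
Apply this to $f(y)=(2|\xi\cdot y|-|\theta\cdot y|)_+$ with $\theta$ fixed. By Lemma \ref{L2d}, Theorem \ref{T3} and (\ref{slopes}),
\[
I_1\leq C\lambda^{-1}v(M')(1+\delta)^2e^\delta\int F|\xi|^2d\sigma\leq\Lambda n^{-3/8}\delta .
\]
Here the factor $e^\delta$ cancels against $v(M)v(M')$. The same bound holds for $I_2$, since $X_M$ is isotropic. Finally, (\ref{slopes}) gives
\[
I_3\leq C\sqrt n\,e^{-\delta}\Lambda n^{-3/4}\delta\leq\eta\delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Ellipsoids give equality. So let $K\in\Ke$ be a body that is not an ellipsoid. We must show that $\cB(K,K^*)<1$. If $\delta(K,K^*)>\ln n$, this follows from (\ref{crude}). Otherwise we place $K$ in the position of Proposition \ref{P2}.

We first note that $\delta>0$. Indeed, if $\delta=0$, then $M=M'=B^n$ by Theorem \ref{T3}. By (\ref{dom}), both $K$ and $K^*$ would then lie in $B^n$, which forces $K=B^n$.

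Consider formula (\ref{polar}) for the pair $K,K^*$. The region where $\rho_K(\theta)\leq r$ and $\rho_{K^*}(\theta')\leq r$ corresponds to parts of the boundaries of $K\cap rB^n$ and $K^*\cap rB^n$. Elsewhere we bound the integrand by $\rho_K^n(\theta)\rho_{K^*}^n(\theta')$ and use Proposition \ref{P4}. With Lemmas \ref{Lmono}, \ref{Lmaj} and \ref{Lexp}, this gives
\[
\cB(K,K^*)\leq\cB(K\cap rB^n,K^*\cap rB^n)+\frac{2\delta}{c_nn^3}\leq\cB(L,L')+\frac{2\delta}{c_nn^3}\leq e^{-\delta}+\eta\delta .
\]
Since $0<\delta\leq\ln n+2$, for large $n$ we have
\begin{equation}\label{last}
1-e^{-\delta}\geq\frac\delta{1+\delta}\geq\frac\delta{\ln n+3}>\eta\delta .
\end{equation}
Hence $\cB(K,K^*)<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For ellipsoids, equality follows from the isoperimetric inequality. Let $K$ be a body that is not an ellipsoid. The product $P(K)P(K^*)$ is invariant under dilations and orthogonal maps, so we may use any invertible linear image of $K$. In John's position $B^n\subset K\subset\sqrt nB^n$, and therefore
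\[
P(K)P(K^*)\leq n|K|\cdot n^{3/2}|K^*|=\sqrt n\,e^{-\delta(K,K^*)}(n\omega_n)^2 .
\]
This settles the case $\delta(K,K^*)>\ln n$.

Otherwise use the position of Proposition \ref{P2}, in which $\delta>0$ as before. By Proposition \ref{P4}, the gradient of $\|\cdot\|_K$ has length at most $3n$. So the part of $\partial K$ outside $rB^n$ has area at most $n\omega_n\cdot3\delta n^{-2}v(K)$. Also $v(K)\leq ev(M)$, because $\ell\geq-1$ in the proof of Proposition \ref{P2}. Lemma \ref{Lmono}, (\ref{polarP}) and Lemma \ref{Lmaj} now give
\[
\frac{P(K)}{n\omega_n}\leq\|F\|_{\frac n{n-1}}+\frac12\int F|\xi|^2d\sigma+3e\delta n^{-2}v(M)\leq v(M)(1+\eta\delta).
\]
The same estimate holds for $K^*$ and $M'$. Thus $P(K)P(K^*)/(n\omega_n)^2\leq e^{-\delta}+\eta\delta$, and this is less than $1$ by (\ref{last}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $L$ now be the convex body in the statement. The hypothesis of (i) says that $\frac12(L-L)\subset K$. The Brunn--Minkowski inequality, applied to projections, gives $\Pi L\subset\Pi K$. Hence
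\[
\cB(L,K^*)\leq\cB(K,K^*)\leq1,
\]
which is (i). For (ii), take $K=\frac12(L-L)$. By Minkowski's first inequality,
\[
|\Pi L||K^*|^{n-1}\leq V(K^*,\dots,K^*,\Pi L)^n=\big(\omega_n\omega_{n-1}\cB(L,K^*)\big)^n\leq(\omega_n\omega_{n-1})^n .
\]
Ellipsoids give equality. Conversely, if equality holds, then $K$ is an ellipsoid by Theorem \ref{T1}, and we may assume that $K=B^n$. Then $L$ has constant width $2$ and $P(L)=n\omega_n\cB(L,B^n)=n\omega_n$. This is the equality case of the inequality between surface area and mean width. Since $n\geq3$, it follows that $L$ is a ball \cite{Schneider}.
\end{proof}

\section{Open problems}

\begin{problem}\label{Pr1}
Does Theorem \ref{T1} hold for all $n\geq6$?
\end{problem}

The ratio (\ref{cyl}) is about $1.012$ for $n=5$ and about $0.976$ for $n=6$. A positive answer would therefore determine exactly the dimensions in which Euclidean spheres are extremal.

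\begin{problem}\label{Pr2}
For large $n$, does every convex body $K\subset\R^n$ have an interior point $z$ with $\cB(K,(K-z)^*)\leq1$?
\end{problem}

This would extend Theorem \ref{T1} to non-symmetric norms. To follow our approach, the fixed point in Proposition \ref{P2} would have to select the origin together with the Euclidean structure.

\end{document}
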